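\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\M}{\mathbf M}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[An obstruction to CR structures with indefinite Levi form]
{A topological obstruction to CR structures\\ with indefinite Levi form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a compact CR manifold of hypersurface type and of dimension $2n+1$, whose Levi form has more than $(n+1)/2$ positive eigenvalues at every point. We prove that all rational characteristic classes of a holomorphic family of CR vector bundles integrate to zero over $\M$. It follows that tori and certain integral homology spheres carry no such CR structure. In particular, they carry no Levi nondegenerate CR structure of signature $(p,q)$ with $|p-q|\geq 2$. The bound on the number of eigenvalues is sharp for every $n$.
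\end{abstract}

\maketitle

\section{Introduction.}\label{Introduction}

Let $\M$ be a compact, connected, smooth manifold of dimension $2n+1$ without boundary. A CR structure of hypersurface type on $\M$ is a subbundle $T''(\M)\subset \C T(\M)$ of rank $n$ such that, with $T'(\M)=\overline{T''(\M)}$,
\begin{equation}\label{CR}
T'(\M)\cap T''(\M)=0,\qquad \left[T''(\M),T''(\M)\right]\subset T''(\M).
\end{equation}
All CR structures below are of this type. They are not assumed to be embeddable.

We ask which manifolds carry a CR structure with a prescribed Levi signature. If the second condition in \eqref{CR} is dropped, this is a question of homotopy theory, even for nondegenerate Levi forms, by the theorem of Borman, Eliashberg and Murphy \cite{BEM}. The problem is whether integrability imposes anything further. It is the CR counterpart of the existence problem for complex structures, which on open manifolds has no obstruction beyond the homotopical one \cite{QT}.

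For definite Levi forms and $n\geq2$ further obstructions are known. In that case $\M$ bounds a complex manifold, and Hodge theory on the filling forces the vanishing of cup products (Durfee and Hain \cite{DH}, Bungart \cite{Bu}, Popescu-Pampu \cite{PP}) and of Chern monomials (Takeuchi \cite{T1}). This approach starts from the abundance of CR functions. If the Levi form is everywhere indefinite, then $\M$ is pseudoconcave and the approach does not apply. Takeuchi asked in \cite{T1} what happens for nondegenerate Levi forms, and in \cite{T2} gave counterexamples to the vanishing results in signature $(\lfloor n/2\rfloor,\lceil n/2\rceil)$. We know of no published obstruction to integrability in the indefinite case.

Our starting point is the stability of global homotopy formulas for $\db_{\M}$, proved by Polyakov \cite{P} in degrees below $q$ for families of compact, regular $q$-pseudoconcave submanifolds. We use stability of the same kind in a different range of degrees. If the signature is $(p,q)$ with $p\geq q+2$, then a homotopy formula with finite-dimensional remainder also holds in the degrees strictly between $q$ and $p$. Such a degree separates the cohomology carried by the two halves of the characteristic set. We show that this separation can be made continuously in holomorphic families, and that this restricts the topology of $\M$.

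We need a few definitions to state the results. Let $\theta$ be a nowhere vanishing real $1$-form annihilating $T'(\M)$. The Levi form is the hermitian form
$$\mathcal L_\theta(L,L')=i\,\theta\left([L,\overline{L'}]\right),\qquad L,L'\in T'(\M).$$
We call the CR structure \emph{$p$-positive} if, for some $\theta$, this form has at least $p$ positive eigenvalues at every point. Nothing is required of the other $n-p$ eigenvalues, which may vanish or change sign. The form $\theta$ and the CR structure orient $\M$.

A CR vector bundle is a complex vector bundle $E$ on $\M$ with an operator $\db$ on the sections of $\Lambda^{\bullet}T''(\M)^*\otimes E$ which has degree one, satisfies the Leibniz rule with respect to $\db_\M$, and has square zero. Flat bundles are examples. So is $\C T(\M)/T''(\M)$, which has the same Chern classes as $T'(\M)$.

Let $B$ be a connected complex manifold. A \emph{holomorphic family} of CR vector bundles is a smooth vector bundle $\E$ on $\M\times B$ with the following data. Each restriction $\E_z$ to $\M\times\{z\}$ has a CR structure $\db_z$. Over each set $U$ of an open cover of $B$, the bundle $\E$ is identified with the pullback of a bundle on $\M$. The transition isomorphisms, and the coefficients of $\db_z$ in these identifications, are smooth on $\M\times U$ and holomorphic in $z$.

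Representations $\pi_1(\M)\to GL_N(\C)$ depending holomorphically on $z$ give such a family. To identify $\E_{z_0}$ with $\E_z$ for $z$ near $z_0$, one glues the identifications given by local flat frames with a partition of unity on $\M$.

Our main result is the following.

\begin{theorem}\label{Main}
Let $\M$ be a compact $p$-positive CR manifold of dimension $2n+1$ with $2p\geq n+2$. Let $\E$ be a holomorphic family of CR vector bundles on $\M$, parametrized by a complex manifold $B$. Then
\begin{equation}\label{Vanishing}
\int_{\M}c=0\qquad\text{in } H^*(B,\Q)
\end{equation}
for every rational polynomial $c$ in the Chern classes of $\E$ and $T'(\M)$.
\end{theorem}

For families of flat bundles, the classes of $\E$ do not depend on the CR structure. So \eqref{Vanishing} is a restriction on the manifold itself. The next theorem gives the basic instance and shows that the bound on $p$ cannot be improved in any dimension. We write $\T^d=\R^d/\Z^d$.

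\begin{theorem}\label{Torus}
Let $1\leq p\leq n$. A compact $p$-positive CR manifold of dimension $2n+1$ admitting a map of nonzero degree to $\T^{2n+1}$ exists if and only if $2p\leq n+1$.
\end{theorem}

Thus $\T^{2n+1}$ has no Levi nondegenerate CR structure of signature $(p,q)$ with $|p-q|\geq2$. Integrability alone is responsible for this. Indeed, by \cite{BEM} the torus has a contact form $\theta$ for which $(\Ker\theta,d\theta)$ is a trivial symplectic bundle. This bundle has complex structures preserving $d\theta$ with every signature.

The obstruction is not confined to the cohomology ring of $\M$.

\begin{theorem}\label{Spheres}
For every $n\geq2$ there is a smooth integral homology sphere $\Sigma$ of dimension $2n+1$ with the following property. For every closed connected manifold $N$ of that dimension, $N\#\Sigma$ has no $p$-positive CR structure with $2p\geq n+2$.
\end{theorem}

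We do not treat higher CR codimension. The Levi forms of our examples in Theorem~\ref{Torus} may degenerate, and we do not decide whether tori of dimension at least five have nondegenerate structures with $|p-q|\leq1$.

The proof of Theorem~\ref{Main} has three steps. In Section~\ref{Estimates} we prove one-sided estimates, which are a form of Kohn's microlocal estimates \cite{FK}, \cite{Ko}. In Section~\ref{Splitting} we cut the tangential complex in a middle degree, continuously over a modification of $B$. The modification is the graph construction used for coherent sheaves by Rossi \cite{R}. In Section~\ref{Index} we use the cut to make a family of Dirac operators invertible, and we apply the index theorem. The link between invertible perturbations and the odd index is due to Melrose and Piazza \cite{MP}. For the link between Szeg\H o projections and Dirac operators see Epstein and Melrose \cite{EM}. The use of families of flat line bundles goes back to Lusztig \cite{Lu}. Section~\ref{Examples} contains the examples.

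\section{One-sided estimates for $\db_\M$.}\label{Estimates}

We fix a real vector field $T$ with $\theta(T)=1$, a hermitian metric on $T'(\M)$, and a volume form on $\M$. Let $E$ be a CR vector bundle with a hermitian metric. We denote by $L^2_r$ the space of square integrable sections of $\Lambda^rT''(\M)^*\otimes E$, by $\|\cdot\|$ its norm, and by $\|\cdot\|_{1/2}$ the Sobolev norm of order $1/2$. We put
$$D=\db+\db^*,\qquad Q(u)=\|\db u\|^2+\|\db^*u\|^2+\|u\|^2=\|Du\|^2+\|u\|^2 .$$
Let $\nabla$ be a unitary connection on $\Lambda^\bullet T''(\M)^*\otimes E$ preserving degrees, and let $\Theta$ be the symmetric part of $-i\nabla_T$. Its principal symbol is the scalar $\tau=\xi(T)$.

\begin{proposition}\label{OneSided}
Let $\M$ be compact and $p$-positive. There is a constant $C$ such that smooth $E$-valued forms $u$ of degree $r$ satisfy
\begin{align}
-\langle\Theta u,u\rangle&\leq C\,Q(u) &&\text{if } r<p,\label{Low}\\
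\langle\Theta u,u\rangle&\leq C\,Q(u) &&\text{if } r>n-p,\label{High}\\
\|u\|^2_{1/2}&\leq C\,Q(u) &&\text{if } n-p<r<p.\label{Middle}
\end{align}
Estimate \eqref{Middle} holds for all $u\in L^2_r\cap\Dom\db\cap\Dom\db^*$. For a holomorphic family of bundles, with metrics and connections depending smoothly on $z$, the constant is locally uniform in $z$.
\end{proposition}

Estimate \eqref{Middle} is the classical consequence of Kohn's condition $Y(r)$. We obtain all three estimates from the next lemma.

\begin{lemma}\label{Matrix}
Let either $s=-1$ and $r<p$, or $s=1$ and $r>n-p$. There is a smooth, positive definite hermitian endomorphism $A$ of $\Lambda^rT''(\M)^*\otimes E$ such that
$$s\re\langle A\Theta u,u\rangle\leq C\,Q(u)$$
for all smooth $u$ of degree $r$.
\end{lemma}

\begin{proof}
Let $L_1,\dots,L_n$ be an orthonormal frame of $T'(\M)$ near a point $x_0$, and let $c_{kl}=\mathcal L_\theta(L_k,L_l)$. Then $[L_k,\bar L_l]=-ic_{kl}T$ modulo $T'(\M)\oplus T''(\M)$. Let $e_k$ be exterior multiplication by the form dual to $\bar L_k$, and let $\iota_k$ be its adjoint. In a unitary frame of $E$, the operator $D$ equals $\sum_k(e_k\bar L_k-\iota_kL_k)$ up to terms of order zero.

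We write $\equiv$ for equality modulo linear combinations of $L_k$, $\bar L_k$ and $1$ with smooth matrix coefficients. From \eqref{CR} and $e_k\iota_l+\iota_le_k=\delta_{kl}$ we get
$$D^2\equiv-\sum_kL_k\bar L_k+\sum_{k,l}c_{lk}\,e_k\iota_l\,\Theta .$$
Hence, for any constants $t_k\in(0,1)$,
$$D^2\equiv\sum_k\left((1-t_k)\bar L_k^*\bar L_k+t_kL_k^*L_k\right)+\mathcal C\,\Theta,
\qquad \mathcal C=\sum_{k,l}c_{lk}\,e_k\iota_l-\sum_kt_kc_{kk}.$$
Since $0<t_k<1$, the first sum absorbs the omitted terms up to a multiple of $\|u\|^2$. So for $u$ supported near $x_0$ we have
\begin{equation}\label{Local}
\re\langle\mathcal C\,\Theta u,u\rangle\leq C\,Q(u).
\end{equation}

Choose the frame so that $(c_{kl}(x_0))$ is diagonal, with entries $\lambda_k$. Then $\mathcal C(x_0)$ is diagonal too. Its entry for a multiindex $J$ with $|J|=r$ is
$$\sum_{k\in J}(1-t_k)\lambda_k-\sum_{k\notin J}t_k\lambda_k .$$
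If $s=1$, let $t_k\to0$ when $\lambda_k>0$, and $t_k\to1$ otherwise. The entry tends to
$$\sum_{k\in J,\ \lambda_k>0}\lambda_k+\sum_{k\notin J,\ \lambda_k\leq0}|\lambda_k|,$$
which is positive because $r>n-p$. If $s=-1$, we make the opposite choice. The entry tends to
$$-\sum_{k\notin J,\ \lambda_k>0}\lambda_k-\sum_{k\in J,\ \lambda_k\leq0}|\lambda_k|,$$
which is negative because $r<p$. In both cases we can fix $t_k\in(0,1)$ so that $s\mathcal C$ is positive definite near $x_0$.

Cover $\M$ by finitely many such neighborhoods, with endomorphisms $\mathcal C_\nu$, and take smooth $\phi_\nu$ supported in them with $\sum\phi_\nu^2=1$. Adding the estimates \eqref{Local} for the forms $\phi_\nu u$ proves the lemma with $A=s\sum\phi_\nu^2\mathcal C_\nu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{OneSided}]
Let $s$, $r$ and $A$ be as in Lemma~\ref{Matrix}. Choose a classical pseudodifferential operator $\Psi$ of order zero which preserves degrees and has a real scalar principal symbol $\psi$. We take $\psi$ supported in $\{s\tau>0\}$ and equal to $1$ on the positive multiples of $s\theta$. Since $[D,\Psi]$ has order zero, $Q(\Psi u)\leq CQ(u)$. Choose also a symmetric operator $\Xi$ of order $-1$ with principal symbol $|\xi|^{-1}$.

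Define a symmetric first order operator $\Pi_s$ on forms of degree $r$ by
$$\langle\Pi_su,u\rangle=s\re\langle A\Theta\Psi u,\Psi u\rangle+\langle\Xi Du,Du\rangle .$$
By the lemma, $\langle\Pi_su,u\rangle\leq CQ(u)$. The principal symbol of $\Pi_s$ is
$$\psi^2|\tau|A+|\xi|^{-1}\left|\xi|_{T''(\M)}\right|^2 .$$
It is nonnegative, and it is positive definite except on the negative multiples of $s\theta$, where $-s\tau>0$. By compactness of the cosphere bundle, $K\Pi_s-s\Theta$ has a positive definite principal symbol for large $K$. G\aa rding's inequality then gives $s\langle\Theta u,u\rangle\leq CQ(u)$, which is \eqref{Low} or \eqref{High}.

If $n-p<r<p$, both signs are available. The symbol of $\Pi_1+\Pi_{-1}$ is positive definite, and G\aa rding's inequality gives \eqref{Middle}. By Friedrichs' lemma, smooth forms are dense in $\Dom\db\cap\Dom\db^*$ for the norm $Q^{1/2}$. So \eqref{Middle} extends to that space.

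In a family, identify $\E_z$ unitarily with $\E_{z_0}$ for $z$ near $z_0$. Then $D_z-D_{z_0}$ and $\Theta_z-\Theta_{z_0}$ have order zero and are locally uniformly bounded. This proves the last assertion.
\end{proof}

\section{Construction of a splitting of the complex.}\label{Splitting}

In this section and the next, $\M$, $\E$ and $B$ are as in Theorem~\ref{Main}. Since $2p\geq n+2$, we can fix an integer $j$ with
$$n-p<j<p .$$
We regard $\db_z$ as a closed operator on $L^2$ with its maximal domain. Let $\mathcal R_z\subset\mathcal Z_z\subset L^2_j(\E_z)$ be its range and its kernel in degree $j$.

These spaces need not depend continuously on $z$, because the cohomology may jump. We look for a continuous family of spaces between them. The spaces $L^2_j(\E_z)$ form a holomorphic Hilbert bundle over $B$. We denote by $\mathbf{Gr}\to B$ the bundle of their closed subspaces, with the topology of norm convergence of orthogonal projections. It is a complex Banach manifold.

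\begin{proposition}\label{Modification}
There is a subset $\widetilde B\subset\mathbf{Gr}$ such that
\begin{itemize}
\item[(i)] $\mathcal R_z\subset W\subset\mathcal Z_z$ for every $(z,W)\in\widetilde B$,
\item[(ii)] the projection $\pi:\widetilde B\to B$ induces a surjection $H_*(\widetilde B,\Q)\to H_*(B,\Q)$.
\end{itemize}
\end{proposition}

We first describe $\mathcal Z_z$ near a point $z_0$. In one of the identifications defining the family we have $\db_z=\db+a$. Here $\db=\db_{z_0}$, and $a=a(z)$ is a bounded operator, holomorphic in $z$, with $a(z_0)=0$. In particular, the domain of $\db_z$ does not depend on $z$.

By \eqref{Middle} and Rellich's lemma, $\db$ has closed range in $L^2_j$ and in $L^2_{j+1}$, and the space $\mathcal H$ of harmonic forms of degree $j$ is finite-dimensional \cite[Section 1.1]{Ho}. Thus
$$L^2_j=\mathcal R\oplus\mathcal H\oplus\mathcal R',\qquad \mathcal R=\mathcal R_{z_0},\quad\mathcal R'=\mathcal Z_{z_0}^\perp .$$
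There is a bounded operator $P:\mathcal R\to L^2_{j-1}$ with $\db P=1$. There is also a bounded operator $P':L^2_{j+1}\to\mathcal R'$ such that $\db P'$ is the orthogonal projection onto the range of $\db$. For $u\in L^2_j\cap\Dom\db$, the form $P'\db u$ is the component of $u$ in $\mathcal R'$.

\begin{lemma}\label{Kernel}
On a small ball $U$ around $z_0$ there are holomorphic families of isomorphisms $\Phi_z$ of $L^2_j$ and of linear maps $b(z):\mathcal H\to L^2_{j+1}$ such that
$$\mathcal Z_z=\Phi_z\left(\mathcal R\oplus\Ker b(z)\right).$$
\end{lemma}

\begin{proof}
Define $\Phi_z$ to be $1+aP$ on $\mathcal R$ and $(1+P'a)^{-1}$ on $\mathcal H\oplus\mathcal R'$. This operator is holomorphic in $z$ and equals the identity at $z_0$, so it is invertible nearby. On $\mathcal R$ it equals $\db_zP$. Since $\db_z^2=0$, we get $\Phi_z\mathcal R\subset\mathcal Z_z$.

For $u\in\mathcal Z_z$, the component of $(1+P'a)u$ in $\mathcal R'$ is $P'(\db u+au)=0$. Hence
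$$(1+P'a)\mathcal Z_z\subset\mathcal R\oplus\mathcal H .$$
It follows that $(1+P'a)\Phi_z$ maps $\mathcal R\oplus\mathcal H$ into itself. Being close to the identity, it maps this space onto itself. Therefore
$$\Phi_z\mathcal R\subset\mathcal Z_z\subset\Phi_z(\mathcal R\oplus\mathcal H).$$

If $h\in\mathcal H$ and $u=\Phi_zh$, then $u=h-P'au$ belongs to $\Dom\db$, and $\db_zu=(1-\db P')au$. So the lemma holds with $b(z)=(1-\db P')\,a\,\Phi_z|_{\mathcal H}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Modification}]
Let $B_0\subset B$ be the largest open set on which the section $z\mapsto\mathcal Z_z$ of $\mathbf{Gr}$ is continuous. Let $\widetilde B$ be the closure of the image of $B_0$ under this section.

We check (i) in a local identification. Let $(z,W)$ be the limit of $(z_\nu,\mathcal Z_{z_\nu})$. For $v\in L^2_{j-1}\cap\Dom\db$, the forms $\db_{z_\nu}v\in\mathcal Z_{z_\nu}$ converge to $\db_zv$. So $\mathcal R_z\subset W$. Every $u\in W$ is a limit of forms $u_\nu$ with $\db u_\nu=-a(z_\nu)u_\nu$. Since $\db$ is closed, $\db_zu=0$. So $W\subset\mathcal Z_z$.

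Now take $U$ as in Lemma~\ref{Kernel}, and let $\rho$ be the maximal rank of $b$ on $U$. Then $B_0\cap U$ is the set where the rank is $\rho$. Its complement in $U$ is a proper analytic subset. Let $\mathbf G$ be the Grassmannian of subspaces of codimension $\rho$ in $\mathcal H$. Choose a bounded map $\ell:L^2_{j+1}\to\C^\rho$ such that $\ell b(z)$ has rank $\rho$ at some point. The closure in $U\times\mathbf G$ of the graph of $\Ker b$ over $B_0\cap U$ is an irreducible component of the analytic set
$$\{(z,S)\in U\times\mathbf G:\ \ell b(z)S=0\}.$$
The map $(z,S)\mapsto(z,\Phi_z(\mathcal R\oplus S))$ is a closed holomorphic embedding of $U\times\mathbf G$ in $\mathbf{Gr}|_U$. It takes this component onto $\pi^{-1}(U)$.

So $\widetilde B$ is a reduced complex space of pure dimension, and $\pi$ is proper, holomorphic, and biholomorphic over $B_0$. The space $\widetilde B$ has a fundamental class in homology with closed supports \cite{BH}, and $\pi_*[\widetilde B]=[B]$. By Poincar\'e duality, every class in $H_*(B,\Q)$ has the form $\gamma\cap[B]$ with $\gamma\in H^*_c(B,\Q)$. It is the image of $\pi^*\gamma\cap[\widetilde B]$. This proves (ii).
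\end{proof}

\section{Vanishing of the index.}\label{Index}

We fix a hermitian metric and a unitary connection on $\E$, so that $D$, $Q$ and $\Theta$ are defined for each $z\in B$. Let $\Gamma$ act as $(-1)^r$ on forms of degree $r$. It anticommutes with $D$ and commutes with $\Theta$. For $\epsilon>0$ the operator
$$\mathcal D_\epsilon=D+\epsilon\,\Gamma\Theta$$
is symmetric and elliptic. For $(z,W)\in\widetilde B$ we define a self-adjoint involution $\sigma$ by
$$\sigma=1\ \text{ on }\ \bigoplus_{r<j}L^2_r\oplus W,\qquad
\sigma=-1\ \text{ on }\ (L^2_j\ominus W)\oplus\bigoplus_{r>j}L^2_r .$$
It commutes with $\Gamma$ and depends continuously on $(z,W)$ in the operator norm.

\begin{proposition}\label{Invertible}
For every compact set $K\subset\widetilde B$ there are $\epsilon,\kappa>0$ such that
$$\left\|(\mathcal D_\epsilon+\kappa\,\Gamma\sigma)u\right\|^2\geq\tfrac14\,Q(u)$$
for all $(z,W)\in K$ and all $\E_z$-valued forms $u$ of Sobolev class $H^1$.
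\end{proposition}

\begin{proof}
All constants below are uniform on $K$. The inclusions $\mathcal R_z\subset W\subset\mathcal Z_z$ show that $\sigma$ preserves the domain of $\db_z$ and commutes with $\db_z$. Being self-adjoint, it also preserves the domain of $\db_z^*$ and commutes with $\db_z^*$. Consequently $Q(\sigma u)=Q(u)$, and the self-adjoint operator $\Gamma\sigma$ anticommutes with $D$ on $\Dom\db_z\cap\Dom\db_z^*$. This gives
\begin{equation}\label{Cross}
\re\langle Du,\Gamma\sigma u\rangle=0 .
\end{equation}

Next we claim that
\begin{equation}\label{Sign}
\re\langle\Theta u,\sigma u\rangle\geq-C_1Q(u).
\end{equation}
Both sides are sums over the degrees, so we may assume that $u$ has degree $r$. For $r<j$ the claim is \eqref{Low}, and for $r>j$ it is \eqref{High}. For $r=j$ we apply \eqref{Middle} to both $u$ and $\sigma u$:
$$|\langle\Theta u,\sigma u\rangle|\leq C\|u\|_{1/2}\|\sigma u\|_{1/2}\leq C_1Q(u).$$

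Finally,
$$\mathcal D_\epsilon^2=D^2+\epsilon^2\Theta^2+\epsilon\,\Gamma[\Theta,D].$$
The commutator has order one, because $\Theta$ has a scalar symbol. The pair $(D,\Theta)$ has an injective symbol, so $\|[\Theta,D]u\|\leq C(\|Du\|+\|\Theta u\|+\|u\|)$. For $0<\epsilon\leq1$ we therefore have
$$\epsilon\,\|[\Theta,D]u\|\,\|u\|\leq\tfrac12\|Du\|^2+\epsilon^2\|\Theta u\|^2+C_2\|u\|^2,$$
with $C_2$ independent of $\epsilon$. Hence
\begin{equation}\label{Uniform}
\|\mathcal D_\epsilon u\|^2\geq\tfrac12\|Du\|^2-C_2\|u\|^2 .
\end{equation}

Put $\kappa^2=C_2+\frac12$. By \eqref{Cross}, \eqref{Sign} and \eqref{Uniform},
\begin{align*}
\left\|(\mathcal D_\epsilon+\kappa\,\Gamma\sigma)u\right\|^2
&=\|\mathcal D_\epsilon u\|^2+\kappa^2\|u\|^2+2\kappa\epsilon\re\langle\Theta u,\sigma u\rangle\\
&\geq\left(\tfrac12-2\kappa\epsilon C_1\right)Q(u).
\end{align*}
It remains to take $\epsilon$ small.
\end{proof}

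\begin{proof}[Proof of Theorem~\ref{Main}]
We first prove that
\begin{equation}\label{RR}
\int_\M\Td(T'(\M))\,\ch(\E)=0\qquad\text{in }H^*(B,\Q).
\end{equation}
By Proposition~\ref{Modification}(ii), it suffices to show that this class pulls back to zero on every finite polyhedron $K$ mapped continuously to $\widetilde B$. Take $\epsilon$ and $\kappa$ from Proposition~\ref{Invertible} for the image of $K$.

On $\M\times\T^1$, with coordinate $t$ on the circle, consider the elliptic operators
$$\mathcal A=\frac{\partial}{\partial t}+2\pi is+\mathcal D_\epsilon .$$
Multiplication by $e^{2\pi it}$ identifies the parameters $s$ and $s+1$. So these operators form a family over $K\times\T^1$, twisted by a line bundle with Chern class $\pm\,dt\wedge ds$.

Give $\M\times\T^1$ the almost complex structure whose $(0,1)$-vectors are spanned by $T''(\M)$ and $\partial_t-i\epsilon T$. Let $\bar\omega$ be the $(0,1)$-form dual to the last vector, and declare it to be a unit form orthogonal to $T''(\M)^*$. Write $u=u_0+u_1$ for the even and odd parts of a form on $\M$. Up to terms of order zero, the operator $\db+\db^*$ of this almost complex manifold sends
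$$u_0-\bar\omega\wedge u_1\quad\text{to}\quad(\mathcal Au)_1+\bar\omega\wedge(\mathcal Au)_0 .$$
So $\mathcal A$ has the symbol of the twisted Dolbeault operator from even to odd forms. The Atiyah--Singer theorem for families \cite{AS} gives
\begin{equation}\label{Family}
\ch(\operatorname{ind}\mathcal A)=\pm\left(\int_\M\Td(T'(\M))\ch(\E)\right)\times[ds]
\qquad\text{in }H^*(K\times\T^1,\Q).
\end{equation}

The operators $\kappa\Gamma\sigma$, acting in the variables of $\M$, are bounded on $L^2(\M\times\T^1)$ and commute with $e^{2\pi it}$. They form a norm continuous family of compact operators from $H^1$ to $L^2$. So $\mathcal A+\kappa\Gamma\sigma$ has the same index as $\mathcal A$. On the $l$-th Fourier coefficient in $t$ it acts as
$$2\pi i(l+s)+(\mathcal D_\epsilon+\kappa\,\Gamma\sigma).$$
The operator in parentheses is self-adjoint, and it is injective by Proposition~\ref{Invertible}. Hence $\mathcal A+\kappa\Gamma\sigma$ and its adjoint are injective for all values of the parameters. The index is therefore zero, and \eqref{Family} proves \eqref{RR}.

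Now let $\mathcal S\subset H^*(\M\times B,\Q)$ be the linear span of the Chern characters of all holomorphic families over $B$. Tensor products and exterior powers of holomorphic families are holomorphic families. So $\mathcal S$ is a ring, and it contains the Chern characters $\sum_lk^l\ch_l(\E)$ of the Adams operations on $\E$, for all $k\geq1$. Varying $k$ shows that it contains each $\ch_l(\E)$, and hence all Chern classes of $\E$. The same applies to the constant family $\C T(\M)/T''(\M)$. Thus $c\cdot\Td(T'(\M))^{-1}\in\mathcal S$, and \eqref{Vanishing} follows from \eqref{RR}.
\end{proof}

We turn to the consequences for the topology of $\M$.

\begin{proposition}\label{Bounds}
Let $\M$ be as in Theorem~\ref{Main}, let $\alpha_1,\dots,\alpha_d\in H^1(\M,\Z)$, and let $c$ be a polynomial in the Chern classes of $T'(\M)$. Then
\begin{equation}\label{Higher}
\int_\M\alpha_1\cdots\alpha_d\,c=0 .
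\end{equation}
Every map $\M\to\T^d$ extends to a compact stably complex manifold with boundary $\M$.
\end{proposition}

\begin{proof}
Over $B=(\C^*)^d$ consider the flat line bundles with holonomy $\gamma\mapsto\prod_kz_k^{\alpha_k(\gamma)}$. For this family, $c_1(\E)=\pm\sum_k\alpha_k\times\beta_k$, where $\beta_1,\dots,\beta_d$ is the standard basis of $H^1(B,\Z)$. Therefore
$$\int_\M c_1(\E)^d\,c=\pm\,d!\left(\int_\M\alpha_1\cdots\alpha_d\,c\right)\beta_1\cdots\beta_d,$$
and Theorem~\ref{Main} gives \eqref{Higher}. The torus has torsion-free homology, so its complex bordism classes are determined by their characteristic numbers \cite{St}. All these numbers are of the form \eqref{Higher}.
\end{proof}

The hypothesis of Theorem~\ref{Main} passes to finite covers. So Proposition~\ref{Bounds} excludes every manifold with a finite cover that maps to a torus with nonzero degree. It also excludes every oriented bundle over the circle whose fiber is not an oriented boundary.

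\begin{proof}[Proof of Theorem~\ref{Spheres}]
Let $d=2n+1$, let $R=\C[z_1^{\pm1},\dots,z_d^{\pm1}]$, and let $G=\bigcup_NGL_N(R)$, with the discrete topology. A representation of a fundamental group in $GL_N(R)$ defines a family $\E$ of flat bundles, holomorphic over $B=(\C^*)^d$. Integrating $\ch_d$ of the universal such family over the compact torus in $B$ defines a class
$$x\in H^d(BG,\Q)=H^d(BG^+,\Q),$$
where $BG^+$ is Quillen's plus construction.

The computation in the preceding proof shows that $x$ is nonzero on the map $\T^d\to BGL_1(R)$ which sends the generators of $\pi_1$ to $z_1,\dots,z_d$. The Chern character is additive, so $x$ is primitive for the $H$-space structure on $BG^+$ given by direct sum. Hence $x$ vanishes on products of homology classes of positive degrees. The rational homology of a connected $H$-space is generated by spherical classes \cite{MM}. So $x$ is nonzero on some element of $\pi_d(BG^+)=K_d(R)$.

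We now use the theorem of Hausmann and Vogel \cite{HV} (see also \cite{JW}). It states that for $d\geq5$ every element of $K_d(R)$ is obtained by applying the plus construction to a map $\Sigma\to BG$, where $\Sigma$ is an integral homology $d$-sphere. We may take $\Sigma$ smooth \cite{Ke}. The image of $\pi_1(\Sigma)$ lies in some $GL_N(R)$. We thus obtain a holomorphic family $\E$ of flat bundles on $\Sigma$ with $\int_\Sigma\ch_d(\E)\neq0$.

If $N\#\Sigma$ had a $p$-positive structure with $2p\geq n+2$, it would be oriented and would map to $\Sigma$ with degree $\pm1$. The pullback of $\E$ would contradict Theorem~\ref{Main}.
\end{proof}

\section{Construction of examples.}\label{Examples}

The remaining part of Theorem~\ref{Torus} rests on the following proposition.

\begin{proposition}\label{Sharp}
For every $n\geq1$ there is a compact real-analytic hypersurface in a complex manifold of dimension $n+1$ which is $\lceil n/2\rceil$-positive and has a map of nonzero degree to $\T^{2n+1}$.
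\end{proposition}

The ambient manifolds are twistor families of the kind introduced by Blanchard \cite{Bl}. The examples are modeled on LeBrun's CR structure \cite{Le} on $\T^3\times S^2$. We write
$$n=2f+k-1\quad\text{with } k\in\{1,2\},\qquad r=f+k,$$
so that $\lceil n/2\rceil=f+k-1$ and $n+1=r+f$.

Let $V=\R^k\oplus\R^{2r-k}$ be Euclidean space, with points $x=(x',x'')$. Let $Z$ be a component of the space of orthogonal complex structures on $V$. The map $J\mapsto V_J^{0,1}$ embeds $Z$ in a Grassmannian as a projective manifold, whose dimension we denote by $m$. Let $A$ be an abelian variety of dimension $f$, and let $Y=Z\times A$. We write $J=J_y$ for the first component of $y\in Y$, and $\dot J_v$ for its derivative along a real vector $v\in T_yY$. The endomorphism $\dot J_v$ is skew and anticommutes with $J$.

We identify $V\times Y$ with the total space of the holomorphic bundle with fibers $(V\otimes\C)/V_J^{0,1}$. Its complex structure is $\mathbb J(w,v)=(Jw,iv)$, and translations of $V$ are holomorphic. For a real function $\phi$ we put
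$$d^c\phi=-d\phi\circ\mathbb J,\qquad\mathcal L\phi(X)=dd^c\phi(X,\mathbb JX).$$
If $\phi$ depends only on $x$, then $dd^c\phi(v,w)=\langle\dot J_v\nabla\phi,w\rangle$ for $v\in T_yY$ and $w\in V$. Since $dd^c\phi$ has type $(1,1)$, we obtain $\dot J_{iv}=J\dot J_v$ and
\begin{equation}\label{Levi}
\mathcal L\phi(w,v)=\phi''(w,w)+\phi''(Jw,Jw)+2\langle\dot J_v\nabla\phi,Jw\rangle .
\end{equation}

For a unit vector $\xi\in V$, the map $J\mapsto J\xi$ is a submersion of $Z$ onto the unit sphere of $\xi^\perp$, by equivariance. Thus $v\mapsto\dot J_v\xi$ maps $T_yY$ onto $\{\xi,J\xi\}^\perp$. Let $Y^*\subset Y$ be the set where $\R^k\cap J\R^k=0$. If $k=1$, then $Y^*=Y$. If $k=2$, the complement of $Y^*$ is given by $Je_1=\pm e_2$ and has real codimension $2f+2$.

For $y\in Y^*$ and $\xi$ in the unit sphere $S^{k-1}\subset\R^k$ we define
$$W_y=(\R^k+J\R^k)^\perp,\qquad N(y,\xi)=\{v\in T_yY:\ \dot J_v\xi\perp W_y\}.$$
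The space $W_y$ is $J$-invariant and has real dimension $2f$. So the spaces $N(y,\xi)$ are complex and form a smooth bundle of real rank $2m$. They are the directions in which the last term of \eqref{Levi} will give no positivity. The next two lemmas supply positivity in these directions.

\begin{lemma}\label{Generic}
There is a connected projective submanifold $F\subset Y^*$ of dimension $f$, mapping to $A$ with positive degree, with the following property. No nonempty real submanifold $S\subset F$ carries a smooth map $\xi:S\to S^{k-1}$ and a smooth nowhere zero vector field $v$ such that $v$ and $iv$ are tangent to $S$ and $v(y)\in N(y,\xi(y))$.
\end{lemma}

\begin{proof}
Put $l=2f+1$. Let $L$ be an ample line bundle on $Y$ whose sections realize all $l$-jets at every point. For $s\in H^0(Y,L)^m$ let $F_s$ be its zero set. By Sard's theorem, for almost every $s$ the set $F_s$ is smooth of dimension $f$ and is contained in $Y^*$. Its degree over $A$ is $L^m\cdot Z>0$.

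Call a curve $\gamma(t)$ in $Y^*$ admissible if $\gamma'(0)\neq0$ and $\gamma'(t)\in N(\gamma(t),\xi(t))$ for some smooth $\xi(t)$. The $l$-jet of such a curve at $0$ is a smooth function of $\gamma(0)$, of the $(l-1)$-jet of $\xi$, and of the $(l-1)$-jets of the $2m$ components of $\gamma'$ in a local frame of $N$. So these jets are parametrized by countably many manifolds of dimension at most $2(m+f)+l(2m+1)$.

The condition $s(\gamma(t))=O(t^{l+1})$ consists of $2m(l+1)$ real equations, linear in $s$. They are independent. Indeed, if $\zeta$ is a holomorphic coordinate with $d\zeta(\gamma'(0))\neq0$, then polynomials in $\zeta$ restrict to arbitrary complex $l$-jets along $\gamma$. By Sard's theorem again, for almost every $s$ the $l$-jets of admissible curves in $F_s$ lie in countably many smooth images of manifolds of dimension at most
$$2(m+f)+l(2m+1)-2m(l+1)=2f+l<2l .$$

Fix such an $s$, and suppose that $S\subset F_s$, $\xi$ and $v$ exist. Consider the solutions of $\gamma'=c(t)\,v(\gamma)$ starting at a fixed point of $S$, where $c$ is a complex polynomial of degree less than $l$ with $c(0)\neq0$. They are admissible curves in $F_s$. In local coordinates, $\gamma^{(\nu+1)}(0)$ equals $c^{(\nu)}(0)v$ plus terms involving only lower derivatives of $c$. So their $l$-jets form an immersed manifold of dimension $2l$, which is a contradiction. We take for $F$ a component of $F_s$ of positive degree over $A$.
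\end{proof}

The following argument is an induction on dimension of the kind used for real-analytic boundaries by Diederich and Forn\ae ss \cite{DF}.

\begin{lemma}\label{Weight}
For every $C>0$ there is a real-analytic function $u$ on $F$ such that
\begin{equation}\label{Positive}
\mathcal Lu(v)>C\left(|v|^2+|\partial u(v)|^2\right)
\end{equation}
for all $y\in F$, $\xi\in S^{k-1}$ and all nonzero $v\in T_yF\cap N(y,\xi)$.
\end{lemma}

\begin{proof}
We regard $F$ as a compact nonsingular real algebraic subset of a Euclidean space, with the induced metric. The triples $(y,\xi,v)$ as in the statement with $|v|=1$ form a compact semialgebraic set $\mathcal K$. We prove that for every real algebraic subset $S\subset F$ there is a polynomial $u$ satisfying \eqref{Positive} on all triples with $y\in S$. We use induction on $\dim S$, starting from the empty set.

Let $g_1,\dots,g_N$ generate the ideal of $S$. Let $\mathcal K_1\subset\mathcal K$ be the set of triples with $y\in S$ and $dg_\nu(v)=dg_\nu(iv)=0$ for all $\nu$. Let $S_1\subset S$ be its projection.

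We claim that $\dim S_1<\dim S$. Otherwise $S_1$ contains a nonempty open subset of the nonsingular locus of $S$. There the common kernel of the $dg_\nu$ is the tangent space of $S$. By semialgebraic choice and generic smoothness \cite{BCR}, the projection $\mathcal K_1\to S_1$ has a smooth section over a smaller open subset. This contradicts Lemma~\ref{Generic}.

The Zariski closure of $S_1$ has the same dimension as $S_1$. So the induction gives a polynomial $u_1$ satisfying \eqref{Positive} on $\mathcal K_1$. Put $u=u_1+\lambda\sum g_\nu^2$. At points of $S$ we have $\partial u=\partial u_1$ and
$$\mathcal Lu(v)=\mathcal Lu_1(v)+2\lambda\sum_\nu\left(dg_\nu(v)^2+dg_\nu(iv)^2\right).$$
Over $S$ the last sum is positive outside $\mathcal K_1$. By compactness, $u$ has the required property for large $\lambda$. The case $S=F$ is the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Sharp}]
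The manifold $X=(\R^k\times\T^{2r-k})\times F$ is the quotient of $V\times F$ by a lattice of translations. It is complex of dimension $n+1$. For a real-analytic function $u$ on $F$, let $\M$ be a component of the hypersurface
$$\rho=\log|x'|+u(y)=0 .$$
It is diffeomorphic to $\T^{2r-1}\times F$. So it maps with nonzero degree to $\T^{2r-1}\times A\cong\T^{2n+1}$.

Consider a point of $\M$ with $x'=t\xi$, where $t>0$ and $|\xi|=1$. If $k=2$, let $\eta\in\R^2$ be a unit vector orthogonal to $\xi$. If $k=1$, the terms with $\eta$ below are to be omitted. For $w\in V$ put $w_\xi=\langle\xi,w\rangle-i\langle\xi,Jw\rangle$, and define $w_\eta$ in the same way. By \eqref{Levi},
$$\mathcal L\rho(tw,v)=\mathcal Lu(v)+|w_\eta|^2-|w_\xi|^2+2\langle\dot J_v\xi,Jw\rangle .$$
The vector $(tw,v)$ is complex tangent to $\M$ exactly when $w_\xi=-2\partial u(v)$.

Write $w=w_0+w_1$, with $w_0\in W_y$ and $w_1\in\R^k+J\R^k$. The numbers $w_\xi,w_\eta$ are coordinates for $w_1$. Since $F\subset Y^*$ is compact, $|w_1|\leq C_0(|w_\xi|+|w_\eta|)$ uniformly. So $(v,w_\eta,w_0)$ are coordinates on the complex tangent space, and there the Levi form equals
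$$h(v,w_\eta)+2\langle\dot J_v\xi,Jw_0\rangle,$$
where the quadratic form $h$ satisfies
$$h(v,w_\eta)\geq\mathcal Lu(v)+\tfrac12|w_\eta|^2-C\left(|v|^2+|\partial u(v)|^2\right).$$
The constant $C$ depends on $F$ but not on $u$. We choose $u$ by Lemma~\ref{Weight} for this $C$. Then $h$ is positive definite on the subspace where $v\in N(y,\xi)$.

Let $\mu(v)$ be the orthogonal projection of $\dot J_v\xi$ to $W_y$. It vanishes exactly when $v\in N(y,\xi)$. On the subspace $w_0=-\lambda J\mu(v)$ the Levi form equals
$$h(v,w_\eta)+2\lambda|\mu(v)|^2,$$
which is positive definite for large $\lambda$. This subspace has real dimension $2(f+k-1)$. So the Levi form has at least $f+k-1=\lceil n/2\rceil$ positive eigenvalues at every point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Torus}]
If $2p\leq n+1$, then $p\leq\lceil n/2\rceil$, and Proposition~\ref{Sharp} gives an example. If $2p\geq n+2$, then \eqref{Higher} with $d=2n+1$ and $c=1$ shows that every map from a compact $p$-positive CR manifold to $\T^{2n+1}$ has degree zero.
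\end{proof}

\begin{thebibliography}{BEM}

\bibitem[AS]{AS} M. F. Atiyah, I. M. Singer, \emph{The index of elliptic operators IV}, Ann. of Math. 93 (1971).

\bibitem[Bl]{Bl} A. Blanchard, \emph{Recherche de structures analytiques complexes sur certaines vari\'et\'es}, C. R. Acad. Sci. Paris 236 (1953).

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BH]{BH} A. Borel, A. Haefliger, \emph{La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France 89 (1961).

\bibitem[BEM]{BEM} M. S. Borman, Y. Eliashberg, E. Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem[Bu]{Bu} L. Bungart, \emph{Vanishing cup products on pseudoconvex CR manifolds}, Contemp. Math. 137 (1992).

\bibitem[DF]{DF} K. Diederich, J. E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. 107 (1978).

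\bibitem[DH]{DH} A. Durfee, R. Hain, \emph{Mixed Hodge structures on the homotopy of links}, Math. Ann. 280 (1988).

\bibitem[EM]{EM} C. Epstein, R. Melrose, \emph{Contact degree and the index of Fourier integral operators}, Math. Res. Lett. 5 (1998).

\bibitem[FK]{FK} G. B. Folland, J. J. Kohn, \emph{The Neumann problem for the Cauchy--Riemann complex}, Princeton Univ. Press, 1972.

\bibitem[HV]{HV} J.-C. Hausmann, P. Vogel, \emph{The plus construction and lifting maps from high dimensional manifolds}, Proc. Sympos. Pure Math. 32, Part 1 (1978).

\bibitem[Ho]{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\db$ operator}, Acta Math. 113 (1965).

\bibitem[JW]{JW} J. D. S. Jones, B. W. Westbury, \emph{Algebraic $K$-theory, homology spheres, and the $\eta$-invariant}, Topology 34 (1995).

\bibitem[Ke]{Ke} M. Kervaire, \emph{Smooth homology spheres and their fundamental groups}, Trans. Amer. Math. Soc. 144 (1969).

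\bibitem[Ko]{Ko} J. J. Kohn, \emph{Estimates for $\db_b$ on pseudoconvex CR manifolds}, Proc. Sympos. Pure Math. 43 (1985).

\bibitem[Le]{Le} C. LeBrun, \emph{Twistor CR manifolds and three-dimensional conformal geometry}, Trans. Amer. Math. Soc. 284 (1984).

\bibitem[Lu]{Lu} G. Lusztig, \emph{Novikov's higher signature and families of elliptic operators}, J. Differential Geom. 7 (1972).

\bibitem[MP]{MP} R. Melrose, P. Piazza, \emph{Families of Dirac operators, boundaries and the $b$-calculus}, J. Differential Geom. 46 (1997).

\bibitem[MM]{MM} J. Milnor, J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).

\bibitem[P]{P} P. L. Polyakov, \emph{Global $\db_{\mathbf M}$-homotopy with $C^k$ estimates for a family of compact, regular $q$-pseudoconcave CR manifolds}, arXiv preprint, 2001.

\bibitem[PP]{PP} P. Popescu-Pampu, \emph{On the cohomology rings of holomorphically fillable manifolds}, arXiv:0712.3484.

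\bibitem[QT]{QT} C. Qian, Z. Tang, \emph{The Gromov--Landweber--Adachi problem concerning complex structures on open manifolds}, arXiv:2612.37064.

\bibitem[R]{R} H. Rossi, \emph{Picard variety of an isolated singular point}, Rice Univ. Studies 54 (1968).

\bibitem[St]{St} R. E. Stong, \emph{Notes on cobordism theory}, Princeton Univ. Press, 1968.

\bibitem[T1]{T1} Y. Takeuchi, \emph{A constraint on Chern classes of strictly pseudoconvex CR manifolds}, SIGMA 16 (2020), 005.

\bibitem[T2]{T2} Y. Takeuchi, \emph{Chern classes of Levi non-degenerate CR manifolds}, arXiv:2610.12785.

\end{thebibliography}

\end{document}
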